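\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[]{Resolution of plurisubharmonic singularities with integer Lelong numbers, and the similarity principle in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\sk}{\medskip\noindent}
\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\nn}{{\bf N}}
\newcommand{\db}{\overline\partial}
\newcommand{\ov}{\overline}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\maketitle

\centerline{\bf Introduction}

\medskip
Here is a special case of the main theorem of Part One.

\sk{\bf Proposition A.} {\em Let $\varphi\not\equiv-\infty$ be plurisubharmonic on a connected complex manifold. Suppose that on every holomorphic disc $\varphi$ is either identically $-\infty$ or has only integer Lelong numbers. Then over any relatively compact open set there is a finite composition of blow-ups $\pi$ such that, in suitable local coordinates,
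$\varphi\circ\pi=\log|w^\alpha|+\psi$, where $\psi$ is plurisubharmonic and all its Lelong numbers vanish.}

\medskip
Part Two applies the same theory to a differential inequality.

\sk{\bf Proposition B.} {\em Let $f\not\equiv0$ be a continuous map from a domain in $\cc^n$ to $\cc^m$, with $|\db f|\leq K|f|$ off $f^{-1}(0)$. Then over any relatively compact open set there is a finite composition of blow-ups $\pi$ such that, in suitable local coordinates, $f\circ\pi=w^\alpha g$, where $g$ is continuous and has no zeros.}

\medskip
The full statements are Theorems A and C. Both rest on Theorem B, which says that a nef b-divisor with integer coefficients, approximable by ideals in a natural norm, is Cartier.

For $\varphi=\log|h|$ and $f=h$, with $h$ a holomorphic map, the two propositions reduce to Hironaka's principalization theorem. Here no ideal is given, and an example in Part Two shows that there may be no ideal with the given singularity. What replaces the ideal is the fact that orders of vanishing along discs are integers.

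Gong and Rosay [G-R] found an integrating factor for $f$ when $n=1$ or $m=1$. They asked whether, in the remaining case, the zero set is at least analytic. We shall see that an integrating factor need not exist, but that one always exists after blowing up.

\bigskip
\begin{center}
Organization of the paper\\ - Part One -
\end{center}
\noindent 1) Results, discussion and an open problem\\
2) Preliminaries on weights\\
3) Weights concentrated at a point\\
4) Proof of Theorem B\\
5) From Theorem B to Theorem A
\begin{center}- Part Two -\end{center}
\noindent 1) The similarity principle and two counter-examples\\
2) Proof of Theorem C

\bigskip
\begin{center}\bf Part One: Singularities with integer Lelong numbers\end{center}

\sk{\bf 1. Results of Part One}

\medskip
A modification is a proper bimeromorphic holomorphic map between complex manifolds. We normalize $dd^c\log|h|=[h=0]$.

\sk{\bf Theorem A.} {\em For a closed positive $(1,1)$-current $T$ on a complex manifold $X$, the following are equivalent.

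(i) For every modification $\pi$ of $X$, all Lelong numbers of $\pi^*T$ are integers.

(ii) Over every open set $X'\Subset X$ there is a finite composition $\pi$ of blow-ups, with smooth centers lying over $\{\nu(T,\cdot)>0\}$, such that
$$\pi^*T=[D]+R,$$
where $D$ is an effective integral divisor with simple normal crossing support and $R$ is a closed positive current all of whose Lelong numbers vanish.}

\medskip
By Siu's theorem, a Lelong number can be computed on almost every line through the point. Hence Proposition A follows from Theorem A.

For a big $(1,1)$-class $\alpha$ on a compact K\"ahler manifold, let $\sigma_E(\alpha)$ be its minimal multiplicity along a prime divisor $E$ on a modification [Bo]. A Zariski decomposition on a modification $\pi$ is an equality $\pi^*\alpha=P+\{N\}$ with $P$ nef and $N=\sum\sigma_E(\alpha)E$. Nakayama [N] showed that there may be none, even for the class of a big divisor.

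\sk{\bf Corollary.} {\em A big class $\alpha$ has a Zariski decomposition with rational $N$ on some modification if and only if there is an integer $r\geq1$ such that $r\sigma_E(\alpha)\in\zz$ for all $E$.}

\medskip
We turn to the algebraic statement. By a {\it regular scheme} we mean an integral, separated, Noetherian, excellent, regular scheme of finite dimension over $\qq$. A {\it model} of $X$ is a regular scheme $W$ obtained by blowing up a nonzero ideal of $X$. Resolutions and log resolutions exist by Temkin [T]. A {\it divisor over} $X$ is a prime divisor $E$ on a model, identified with its valuation $\ord_E$. Its log discrepancy is $A(E)=A_X(E)=1+\ord_EK_{W/X}$. Our reference for these notions is [J-M]. For an ideal or a $\qq$-Cartier divisor $\fa$, we write $\ord\fa$ for the function $E\mapsto\ord_E\fa$.

\sk{\bf Definition.} A {\it weight} on $X$ is a function $\phi\geq0$ on the set of divisors over $X$ such that, for every $\epsilon>0$, there are a nonzero ideal $\fa$ and a number $c>0$ with $|\phi-c\ord\fa|\leq\epsilon A$. It is {\it integral} if its values are integers. It {\it descends} to a model $W$ if $\phi=\ord D$ for a divisor $D$ on $W$.

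\medskip
Up to sign, weights are the qpsh functions of Hu [Hu], who builds on [B-F-J] and [J-M]. In the language of b-divisors, $-\phi$ is nef over $X$, and descending means being Cartier.

\sk{\bf Theorem B.} {\em Every integral weight on a regular scheme descends to a model.}

\sk{\bf Discussion and an open problem.}

\medskip
On surfaces, Theorem A follows from the attenuation theorems of Favre and Jonsson [F-J] and Guedj [G], which make the Lelong numbers of $R$ smaller than any given $\epsilon$. Their proofs are two-dimensional. Kedlaya [K] showed in all dimensions that one particular integral b-divisor, the irregularity of a flat meromorphic connection, is Cartier. His proof relies on the existence of good formal structures. We know of no earlier general result of this kind in dimension $\geq3$.

Rationality cannot replace integrality.

\sk{\bf Example.} On the bidisc let $\varphi=\sup_{0\leq a\leq1}\bigl(a^2\log|z_1|+(1-a)^2\log|z_2|\bigr)$. Along a divisor on which $z_1,z_2$ vanish to orders $x,y$, not both zero, the Lelong number of $\varphi$ is $xy/(x+y)$. These numbers are rational. Since they are not piecewise linear in $(x,y)$, no modification resolves $\varphi$.

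\medskip
We prove Theorem B by induction on the dimension. We repeatedly extract a divisor computing the log canonical threshold of what is left of $\phi$. Such a divisor exists by a theorem of Xu together with integrality, and the process stops by a theorem of Birkar and Zhang. The pattern of extraction, adjunction and global ACC comes from [H-M-X] and [B-Z], where the b-divisor is Cartier by assumption. The argument is not effective, which leaves a question.

\sk{\bf Problem.} In Theorem A, is it enough to principalize the multiplier ideals of $T,2T,\dots,NT$, for some $N$ depending only on $\dim X$?

\bigskip\noindent{\bf 2. Preliminaries on weights}

\medskip
For a nonzero ideal $\fa$ and its multiplier ideals we have
$$\ord\fa\leq C_\fa A,\qquad c\ord\fa-A\leq\ord\cJ(\fa^c)\leq c\ord\fa.\leqno(1)$$
The first two inequalities are read off a log resolution. The last follows from subadditivity ([J-M], Appendix), which gives $\fa^{\lceil jc\rceil}\subset\cJ(\fa^c)^j$ for all $j$. The ideals $\fj_t$ below are the algebraic form of Demailly's approximation.

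\sk{\bf Lemma 2.1.} {\em Let $\phi$ be an integral weight on $X$.

(a) For each integer $t\geq1$ there is a nonzero ideal $\fj_t$ with
$$t\phi-2A\leq\ord\fj_t\leq t\phi.\leqno(2)$$

(b) There is a closed set $Z(\phi)\neq X$ such that $\phi(E)>0$ if and only if the center of $E$ lies in $Z(\phi)$. Every $\fj_t$ is trivial off $Z(\phi)$.

(c) For a model $W$, the sum $D_W=\sum_{E\subset W}\phi(E)E$ is finite, and $\phi_W=\phi-\ord D_W$ is an integral weight on $W$. If $W'$ dominates $W$, then $\phi_{W'}\leq\phi_W$.}

\sk{\bf Proof.} (a) Take any sequence with $|t\phi-c_i\ord\fa_i|\leq\epsilon_iA$, where $1\geq\epsilon_i\to0$. Put $\fj_t=\sum_i\cJ(\fa_i^{c_i})$ and apply (1).

(b) Fix $t>2\dim X$ and let $Z(\phi)$ be the zero set of $\fj_t$. If the center of $E$ lies in $Z(\phi)$, then $\phi(E)>0$ by (2). Let $p\notin Z(\phi)$ be a nongeneric point. The divisor $\ord_p$ obtained by blowing up $p$ has $A\leq\dim X$. So (2) gives $\phi(\ord_p)<1$, hence $\phi(\ord_p)=0$. Then every $\fj_s$ is trivial at $p$. For $E$ centered at $p$ we get $s\phi(E)\leq2A(E)$ for all $s$, so $\phi(E)=0$.

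(c) Finiteness follows from (b). Write $\fj_t\cO_W=\fj'_t\cdot\cO_W(-F_t)$, where $F_t$ is the divisorial part. By (2), $tD_W-F_t$ is effective, is supported in $D_W$, and has coefficients bounded independently of $t$. Also $A_X\leq CA_W$ by (1). Therefore
$$|\phi_W-t^{-1}\ord\fj'_t|\leq C'A_W/t.$$
Finally $\phi_{W'}=(\phi_W)_{W'}\leq\phi_W$. \hfill QED

\medskip
Thus Theorem B asserts that $Z(\phi_W)=\emptyset$ for some $W$. Weights restrict to localizations. Every model of a localization of $W$ is dominated by the localization of a model of $W$: extend the ideal that is blown up, and resolve. We call this {\it spreading out}.

Now let $W$ be a smooth variety over an algebraically closed field, $S\subset W$ a smooth prime divisor, and $F$ a divisor over $S$. At the center of $F$, the pair $(W,S)$ is formally isomorphic to $(S\times{\bf A}^1_\tau,S\times0)$. For an integer $s\geq1$ we can therefore define a divisor $F_s$ over $W$ by
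$$\ord_{F_s}\sum a_i\tau^i=\min_i(\ord_Fa_i+is).$$
It satisfies $A_W(F_s)=A_S(F)+s$ and $\ord_{F_s}S=s$.

\sk{\bf Lemma 2.2.} {\em Let $\phi$ be an integral weight on $W$ with $\phi(S)=0$. Then $\phi|_S(F)=\lim_{s\to\infty}\phi(F_s)$ defines an integral weight on $S$. For a constant $C$ independent of $t$,}
$$t\phi|_S-CA_S\leq\ord(\fj_t|_S)\leq t\phi|_S.\leqno(3)$$

\noindent{\bf Proof.} By (2), $\fj_t|_S\neq0$. The function $s\mapsto\ord_{F_s}\fj_t$ is concave and increases to $\ord_F(\fj_t|_S)$. So $u(s)=\phi(F_s)$ is concave, nondecreasing and integer valued. In particular $u(s)\geq s-1$ up to and including the first $s$ at which $u$ reaches its supremum. By (2),
$$\ord_F(\fj_t|_S)\geq tu(s)-2A_S(F)-2s.$$
Taking $t=3$ shows that $u$ is bounded. Its maximum $u_0$ is reached at some $s\leq u_0+1$, so
$$tu_0-2A_S(F)-2u_0-2\leq\ord_F(\fj_t|_S)\leq tu_0.$$
Taking $t=3$ again and using (1), we get $u_0\leq C'A_S(F)$. This proves (3). \hfill QED

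\medskip
The next two lemmas are essentially classical.

\sk{\bf Lemma 2.3.} {\em Let $u\geq0$ be continuous, concave and homogeneous on $\rr_{\geq0}^r$, with integer values on $\nn^r$. Then $u$ is the minimum of finitely many linear forms with coefficients in $\nn$.}

\sk{\bf Proof.} For $\alpha\in\zz_{>0}^r$ put $u_\alpha(\beta)=\lim_{j\to\infty}(u(j\alpha+\beta)-ju(\alpha))$. This directional derivative is concave and homogeneous on $\rr^r$, is integer valued on $\zz^r$, and majorizes $u$. It satisfies $u_\alpha(\beta+s\alpha)=u_\alpha(\beta)+su(\alpha)$. Repeat the operation at each of the $r$ basis vectors. The result is a linear form $l\geq u$ with integer coefficients and $l(\alpha)=u(\alpha)$. The coefficients are nonnegative because $u\geq0$. By Dickson's lemma, these forms have only finitely many minimal elements. \hfill QED

\sk{\bf Lemma 2.4.} {\em Let $V$ be a regular scheme, projective over an affine scheme, and let $M$ be a divisor on $V$. Suppose that on each model of $V$ there are divisors $\Theta_t$ $(t\geq1)$, taken from a finite set, such that $|tM+\Theta_t|$ is nonempty and has no fixed component. Then $M\cdot C\geq0$ for every curve $C$ in a closed fiber.

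In particular, if an integral weight on an affine regular scheme descends to $W$, then $D_W\cdot C\leq0$ for all such curves.}

\sk{\bf Proof.} The case $V=C$ is clear. Otherwise choose a model with a prime divisor $F$ mapping onto $C$. Let $\gamma$ be a complete intersection curve of ample divisors on $F$. A member of $|tM+\Theta_t|$ not containing $F$ shows that $(tM+\Theta_t)\cdot\gamma\geq0$. Divide by $t$ and let $t\to\infty$. For the last assertion, use the linear systems given by the ideals $\fj_t$, as in the proof of Lemma 2.1(c). \hfill QED

\bigskip\noindent{\bf 3. Weights concentrated at a point}

\medskip
Theorem B is trivial in dimension $\leq1$. In Sections 3 and 4 we fix $n\geq2$ and {\it assume Theorem B in dimensions $<n$}.

In this section $k$ is an algebraically closed field of characteristic $0$, $X={\bf A}^n_k$, and $\fm$ is the ideal of the origin. We consider integral weights with $\phi\leq\ell\ord\fm$ for some $\ell$. Call $Y\to X$ {\it admissible} if it is projective, birational and an isomorphism off the origin, and $Y$ is $\qq$-factorial and klt. Define $D_Y$ and $\phi_Y=\phi-\ord D_Y$ as for models, and put $A_Y=A_X-\ord K_{Y/X}$.

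\sk{\bf Proposition 3.1.} {\em There is a constant $C_0$, depending only on $n$ and $k$, with the following property. For every such $\phi$ there is an admissible $Y$ with $\phi_Y=0$, all of whose exceptional divisors satisfy $A_X(E)\leq C_0\phi(E)$.}

\medskip
The proof of Lemma 2.1(c) applies to $Y$, once $\fj_t$ is replaced by a power whose divisorial part is Cartier. It gives $0\leq\phi_Y\leq\phi$, which needs only $\qq$-factoriality. It also gives, for each $\epsilon>0$, an ideal $\fa$ on $Y$ and $c>0$ with
$$|\phi_Y-c\ord\fa|\leq\epsilon A_Y.\leqno(4)$$
If $\phi_Y\neq0$, put
$$\lambda(Y)=\inf_EA_Y(E)/\phi_Y(E)\in(0,\infty).$$
We say that $E$ {\it computes} $\lambda(Y)$ if it attains the infimum.

\sk{\bf 3.1. The threshold is computed by a divisor.}

\medskip
We use Xu's theorem ([X], Theorem 1.1): {\it for a graded sequence of ideals $\fa_\bullet$ on a klt variety, the infimum of $A(v)/v(\fa_\bullet)$ over real valuations, if finite, is attained at a quasi-monomial valuation.} The reduction to graded sequences follows [J-M].

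Write $\lambda=\lambda(Y)$. Consider an inequality bounding a linear combination of orders of ideals by a positive multiple of $A$. If it holds for divisors, it holds for all real valuations, as one sees on a log resolution. So $\phi(v)=\lim t^{-1}v(\fj_t)$ exists when $A_X(v)<\infty$, and the convergence is uniform where $A_X$ is bounded. Moreover (4) and the inequality $A_Y-\lambda\phi_Y\geq0$ extend to these $v$.

Take a minimizing sequence of divisors. They are centered over the origin, and we normalize them by $v(\fm)=1$. Then $\phi_Y\leq\ell$ along the sequence, so $A_Y$ and $A_X$ are bounded, and $A_Y-\lambda\phi_Y\to0$. The set $\{v(\fm)=1,\ A_X(v)\leq M\}$ is compact and $A_X$ is lower semicontinuous ([J-M], Section 5). Hence there is a valuation $v_0$ with $A_Y(v_0)=\lambda\phi_Y(v_0)>0$.

Apply Xu's theorem on $Y$ to $\fa_j=\{h:v_0(h)\geq j\}$. We obtain a quasi-monomial $w$ with $w(\fa_\bullet)=1$ and $A_Y(w)\leq A_Y(v_0)$. Any ideal $\fa$ on $Y$ satisfies $\fa^j\subset\fa_{\lfloor jv_0(\fa)\rfloor}$, so $w(\fa)\geq v_0(\fa)$. By (4), $\phi_Y(w)\geq\phi_Y(v_0)$. Thus $A_Y(w)=\lambda\phi_Y(w)$.

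The valuation $w$ belongs to a cone of valuations $v_\beta$, $\beta\in\rr_{\geq0}^r$, that are monomial in fixed coordinates on a model. For $0\neq\beta\in\nn^r$, $v_\beta$ is an integer multiple of some $\ord_E$. So Lemma 2.3 applies to $\beta\mapsto\phi(v_\beta)$. The function $A_X(v_\beta)$ is linear, and $v_\beta(D_Y)$ and $v_\beta(K_{Y/X})$ are rational piecewise linear. Hence $A_Y-\lambda\phi_Y$ is linear on a rational polyhedral cone containing $w$. It is nonnegative and vanishes at $w$, so it vanishes on a nonzero face. A lattice point of that face gives a divisor computing $\lambda$.

\sk{\bf 3.2. Extraction.}

\medskip
We use [B-C-H-M], Corollary 1.4.3: {\it if $(Y,\Delta)$ is klt and $E$ is an exceptional divisor over $Y$ with log discrepancy $<1$, there is a projective birational $g\colon Y_1\to Y$, with $Y_1$ $\qq$-factorial, whose only exceptional divisor is $E$.}

Let $E$ compute $\lambda$. It is exceptional over $Y$, since $\phi_Y(E)>0$. Take $\lambda'<\lambda$ close to $\lambda$, and then $\epsilon$ small in (4). The function $A_Y-\lambda'c\ord\fa$ is then positive, and it is less than $1$ at $E$. Let $\Delta$ be $\lambda'c$ times an average of many general members of an ample twist of $\fa$. The cited result gives $g\colon Y_1\to Y$.

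Since $Y$ is $\qq$-factorial, $-E$ is $g$-ample and $g$ is an isomorphism off $E$. From $K_{Y_1}=g^*K_Y+(A_Y(E)-1)E$ and $D_{Y_1}=g^*D_Y+\phi_Y(E)E$ we get
$$K_{Y_1}+E-\lambda D_{Y_1}=g^*(K_Y-\lambda D_Y),\leqno(5)$$
$$A_{Y_1}-\ord E-\lambda\phi_{Y_1}=A_Y-\lambda\phi_Y\geq0.\leqno(6)$$
Thus $(Y_1,E)$ is lc and $Y_1$ is admissible. If $\phi_{Y_1}\neq0$, then $\lambda(Y_1)\geq\lambda$.

\sk{\bf Lemma 3.2.} {\em In a sequence of such extractions, $\lambda$ cannot remain constant forever.}

\sk{\bf Proof.} We first show that the divisors computing $\lambda(Y)$ have only finitely many centers on $Y$. Let $W$ range over the models dominating $Y$. The images of $Z(\phi_W)$ in $Y$ are closed and decrease with $W$. So there is a smallest one, $\Xi$.

If $\xi\in Y$ is not a closed point, then $W\times_Y\Spec\cO_{Y,\xi}$ has dimension $<n$. By the induction hypothesis and spreading out, $\xi\notin\Xi$. Hence $\Xi$ is finite. Over $Y\setminus\Xi$, the function $A_Y-\lambda\phi_Y$ is the log discrepancy function of a simple normal crossing $\rr$-divisor on a high model. The divisors at which it vanishes are centered at strata. This proves finiteness.

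Suppose now that $\lambda(Y_1)=\lambda(Y)$. By (6), a divisor computing $\lambda(Y_1)$ is not centered in $E$, and it also computes $\lambda(Y)$. The center $g(E)$ is therefore lost, and the number of centers drops. \hfill QED

\sk{\bf 3.3. The thresholds satisfy the ascending chain condition.}

\medskip
A projective {\it generalized lc pair} $(\Sigma,B+\mu M)$ is given by a resolution $\Sigma'$ of a normal projective variety $\Sigma$, a nef Cartier divisor $M$ on $\Sigma'$, a number $\mu\geq0$, and an $\rr$-divisor $B'$ on $\Sigma'$. One requires that $B'$ push forward to $B\geq0$, that $(\Sigma',B')$ have nonnegative log discrepancies, and that $K_{\Sigma'}+B'+\mu M$ be pulled back from $\Sigma$.

We use the global ACC theorem ([B-Z], Theorem 1.6): {\it fix $d$ and a set $\Lambda\subset\rr_{\geq0}$ satisfying the descending chain condition. There is a finite set $\Lambda^0$ with the following property. If $\dim\Sigma=d$, if $K_{\Sigma'}+B'+\mu M\equiv0$, and if $\mu$ and the coefficients of $B$ lie in $\Lambda$, then these coefficients lie in $\Lambda^0$, and so does $\mu$ unless $M\equiv0$.} (When $M\equiv0$, first pass to a $\qq$-factorial model as in [B-Z], Lemma 4.5. This only adds components of coefficient $1$, and $M$ can then be dropped.)

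\sk{\bf Lemma 3.3.} {\em The set of all numbers $\lambda(Y)$, for all $\phi$ and all admissible $Y$, contains no strictly increasing infinite sequence.}

\sk{\bf Proof.} We attach a generalized pair to each extraction $g\colon Y_1\to Y$. Let $\rho\colon W\to Y_1$ be a log resolution of $(Y_1,E)$, and let $S$ be the strict transform of $E$. It is a smooth projective variety of dimension $n-1$. Write
$$K_W+S+B_W=\rho^*(K_{Y_1}+E),\qquad \Gamma=D_W-\rho^*D_{Y_1}.$$
The divisor $\Gamma$ is effective, and neither $B_W$ nor $\Gamma$ contains $S$. By Lemma 2.2 and the induction hypothesis, there are a model $\sigma\colon S'\to S$ and an effective integral divisor $P$ on $S'$ with $\phi_W|_S=\ord P$. Define a Cartier divisor class $M$ and a divisor $B'$ by
$$M=-\sigma^*(D_W|_S)-P,\qquad K_{S'}+B'=\sigma^*\bigl(K_S+(B_W+\lambda\Gamma)|_S\bigr)+\lambda P.$$
Then $K_{S'}+B'+\lambda M$ is the pull-back of (5).

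\sk{\bf Step 1.} {\it $M$ is nef.} Write $\fj_i\cO_W=\fj'_i\cdot\cO_W(-F_i)$ as in Lemma 2.1(c). Since $X$ is affine, $\fj'_i\otimes\cO_W(-F_i)$ is globally generated. Let $H$ be very ample on $W$. For $t$ fixed and $i$ large, $H-tD_W+\frac tiF_i$ is ample. By Nadel vanishing and Mumford regularity over $X$ (see [L], Section 9.4),
$$\cJ\bigl((\fj'_i)^{t/i}\bigr)\otimes\cO_W(H'-tD_W),\qquad H'=K_W+(n+1)H,$$
is globally generated. By the proof of Lemma 2.1(a), the sum of these multiplier ideals over large $i$ can serve as the $t$-th ideal of the weight $\phi_W$.

Restrict this ideal to $S$ and pull it back to any model of $S'$. By (3), its divisorial part differs from the pull-back of $tP$ by a divisor with fixed support and bounded coefficients. Lemma 2.4 now shows that $M$ is nef.

\sk{\bf Step 2.} {\it $(S',B')$ has nonnegative log discrepancies.} Inequality (6) reads
$$A_W-\ord(S+B_W+\lambda\Gamma)-\lambda\phi_W\geq0.$$
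Evaluate it at $F_s$ and let $s\to\infty$. The limit is the log discrepancy of $(S',B')$ at $F$.

\sk{\bf Step 3.} {\it The coefficients.} On the normalization $E^\nu$ of $E$, the push-forward of $B'$ is ${\rm Diff}+\lambda G$. Here Diff is the different of $(Y_1,E)$, and $G\geq0$ is the push-forward of $\sigma^*(\Gamma|_S)+P$.

Let $Q$ be a prime divisor of $E^\nu$. By [Sh], Proposition 3.9, there are two cases. In the first, Diff has coefficient $1$ along $Q$, and then $G$ has coefficient $0$ by Step 2. In the second, Diff has coefficient $1-1/m$, and $m$ times any Weil divisor on $Y_1$ is Cartier at the generic point of the image of $Q$. Then $m\Gamma$ is integral over that point, because $D_{Y_1}$ and $D_W$ are integral. So the coefficient of ${\rm Diff}+\lambda G$ along $Q$ is
$$1-\frac{1-j\lambda}{m}\leq1,\qquad j\in\nn,\leqno(7)$$
and $j\geq1$ exactly when $Q$ is a component of $G$.

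\sk{\bf Step 4.} Let $\Sigma$ be a general fiber of the Stein factorization of $E^\nu\to g(E)$, and let $\Sigma'$ be its preimage in $S'$. Then $1\leq\dim\Sigma\leq n-1$. By restriction we obtain a generalized lc pair on $\Sigma$, which is numerically trivial by (5). The class $\sigma^*(\Gamma|_S)+P+M$ is the pull-back of $-D_{Y_1}$, and $-D_{Y_1}\equiv-\phi_Y(E)E$ is ample on $\Sigma$. Hence $G|_\Sigma\neq0$ or $M|_{\Sigma'}\not\equiv0$.

Suppose that $\lambda_1<\lambda_2<\cdots$ are thresholds. Let $\Lambda$ consist of $1$, the $\lambda_i$, and the numbers (7) with $\lambda=\lambda_i$. Since $j\leq1/\lambda_1$ in (7), $\Lambda$ satisfies the descending chain condition. So there is a finite set which contains, for every $i$, either $\lambda_i$ or a number (7) with $\lambda=\lambda_i$ and $j\geq1$. If that number is $1$, then $\lambda_i=1/j$. If it is $b<1$, then $m\leq1/(1-b)$. In all cases only finitely many values of $\lambda_i$ are possible, a contradiction. \hfill QED

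\sk{\bf 3.4. End of proof of Proposition 3.1.}

\medskip
By Lemma 3.3, the set of thresholds has a largest element $C_0$. Start from $Y=X$ and keep extracting. By Lemmas 3.2 and 3.3 the process stops, and it stops at some $Y$ with $\phi_Y=0$.

Suppose that at some stage all exceptional divisors satisfy $A_X\leq C_0\phi$. Then $K_{Y/X}\leq C_0D_Y$. The next divisor $E$ therefore satisfies
$$A_X(E)=A_Y(E)+\ord_EK_{Y/X}\leq C_0\phi_Y(E)+C_0\ord_ED_Y=C_0\phi(E).$$
This proves the proposition.

\bigskip\noindent{\bf 4. Proof of Theorem B}

\sk{\bf Lemma 4.1.} {\em Let $(R,\fm)$ be an excellent regular local $\qq$-algebra of dimension $n$, and let $\phi$ be an integral weight on $\Spec R$.

(a) For each integer $\ell\geq1$, the weight $\phi^\ell=\min(\phi,\ell\ord\fm)$ descends to a model.

(b) There is a $t$ such that $\phi(E)\leq\ord_E\fj_t$ for all $E$ centered at $\fm$.}

\sk{\bf Proof.} The ideals $\fj_t+\fm^{t\ell}$ satisfy (2) for $\phi^\ell$. Let $\kappa$ be the residue field, so that $\widehat R\cong\kappa[[z_1,\dots,z_n]]$. Ideals containing a power of $\fm$ are the same for $R$ and for the origin of ${\bf A}^n_\kappa$, and their blow-ups have the same completions along the closed fiber. By Zariski's lemma, every divisor centered at $\fm$ appears on such a blow-up. So these divisors correspond to each other, with the same orders and log discrepancies ([J-M], Proposition 5.13).

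The extension to an algebraic closure $k$ of $\kappa$ is unramified, so it too preserves orders and log discrepancies. Thus $\phi^\ell$ becomes an integral weight on ${\bf A}^n_k$, and Proposition 3.1 gives an admissible $Y$ for it.

(a) $Y$ is the blow-up of an ideal supported at the origin. Multiply this ideal by its finitely many Galois conjugates. A power of the product is defined over $\kappa$, and hence defines an ideal of $R$. The weight $\phi^\ell$ descends to any model dominating the blow-up of that ideal.

(b) Take $t\geq2C_0+1$. This choice does not depend on $\ell$. On each exceptional divisor $E$ of $Y$ we have
$$\ord_E(\fj_t+\fm^{t\ell})\geq t\phi^\ell(E)-2A(E)\geq\phi^\ell(E).$$
So the divisor on $Y$ of any element of this ideal is $\geq D_Y$. Pulling back, we get $\ord\fj_t\geq\ord D_Y=\phi^\ell$. Now let $\ell\to\infty$. \hfill QED

\medskip
We finish one valuation at a time, in the manner of Zariski. Let $\phi$ be an integral weight on a regular scheme $X$ of dimension $n$. Suppose that $Z(\phi_W)\neq\emptyset$ for every model $W$. The space of Krull valuations with a center on $X$ is quasi-compact. So there is a valuation $V$ whose center on every $W$ lies in $Z(\phi_W)$. Ranks are finite by Abhyankar's inequality, and we choose such a $V$ of least rank. It is not the trivial valuation.

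Let $\Delta$ be the smallest nonzero convex subgroup of the value group of $V$; it is archimedean. Let $V'$ be the valuation obtained by dividing by $\Delta$. By minimality, there is a model $W$ on which the center $\eta$ of $V'$ is not in $Z(\phi_W)$. The center $p$ of $V$ is a specialization of $\eta$. Put $(R,\fm)=\cO_{W,p}$, and let $\psi$ be the restriction of $\phi_W$ to $\Spec R$. If $\dim R<n$, the induction hypothesis and spreading out contradict the choice of $V$. So $\dim R=n$.

Apply Lemma 4.1(b) to $\psi$. The ideal $\fj_t$ obtained there is trivial at $\eta$, so it contains an element $q$ with $V'(q)=0$, that is, $V(q)\in\Delta$. Since $V(\fm)>0$, there is an integer $\ell\geq1$ with $V(q)\leq\ell V(\fm)$.

By Lemma 4.1(a) and spreading out, there is a model $W'$ of $W$ such that, over $\Spec R$, we have $\psi^\ell=\ord D'$ for a divisor $D'$ on $W'$, and the ideal $(q)+\fm^\ell$ is locally principal on $W'$. Let $p'$ be the center of $V$ on $W'$. The element $q$ has the least $V$-value in this ideal, so it generates the ideal at $p'$. For $E$ centered at $p'$ we therefore have
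$$\psi(E)\leq\ord_Eq\leq\ell\ord_E\fm,\qquad\text{so}\qquad\psi(E)=\psi^\ell(E)=\ord_ED'.$$
Since $\psi\geq\psi^\ell$, the divisor of $\psi$ on $W'$ is $\geq D'$. Hence $\phi_{W'}(E)=\psi_{W'}(E)\leq0$, and $p'\notin Z(\phi_{W'})$. This contradiction proves Theorem B.

\bigskip\noindent{\bf 5. From Theorem B to Theorem A}

\medskip
The local ring $\cO_x$ of a complex manifold is excellent and regular. A model of $\Spec\cO_x$ defines a projective modification of a neighborhood of $x$, with the same orders of vanishing and log discrepancies. So Theorem B produces local modifications, and we have to glue them. Call two divisors on modifications {\it compatible} if they have the same pull-back to a common modification, over the open set where both are defined.

\sk{\bf Proposition 5.1.} {\em Let $X$ be a complex manifold of dimension $n$. Suppose that each $x\in X$ has a neighborhood $U$, a projective modification $\pi\colon W\to U$, and an effective integral divisor $D$ on $W$ with $D\cdot C\leq0$ for all curves $C\subset\pi^{-1}(x)$. Suppose that these divisors are pairwise compatible, and let $Z$ be the union of their images.

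Then over any $X'\Subset X$ there is a finite composition of blow-ups, with smooth centers lying over $Z$, which carries a simple normal crossing divisor compatible with all the $D$.}

\sk{\bf Proof.} Put $N=2n+1$. For $a\in\{N,N+1\}$ and $r\geq1$ define
$$\fc_{a,r}=\pi_*\cO_W\bigl(r(K_{W/U}-aD)\bigr)\subset\cO_U.$$
These ideals do not change when $W$ is replaced by a higher modification. So they glue to coherent ideals on $X$, which are trivial off $Z$.

We use the minimal model program for projective morphisms of analytic spaces [Fu]. For klt pairs over a neighborhood of a point, it provides the cone, contraction and base point free theorems and the bound $2n$ for the length of extremal rays. When the boundary is big, it provides a terminating program with scaling ([Fu], Theorem 1.7).

Since $-D$ is nef and big over $x$, we have $-ND\sim_\qq\Delta$ with $(W,\Delta)$ klt. Run the program for $K_W+\Delta$. We argue as in [B-Z], Lemma 4.4. A contracted ray is $K$-negative, so it contains a curve $C$ with $-K\cdot C\leq2n$. Then $0\leq-ND\cdot C<2n$, which forces $D\cdot C=0$. Hence at every step the transform of $D$ remains Cartier and compatible with $D$, and its negative remains nef. Each step is $K$-negative and $D$-trivial, so it preserves the ideals $\fc_{a,r}$.

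Let $W_1$ be the last model and $D_1$ the transform of $D$. Both divisors $K_{W_1}-aD_1$ are nef over $x$. By the base point free theorem they are semiample over a neighborhood of $x$. For all sufficiently divisible $r$ we get there $\fc_{a,r}\cO_{W_1}=\cO_{W_1}(r(K_{W_1/U}-aD_1))$, and so
$$\fc_{N+1,r}\,\cO_{W_1}=\fc_{N,r}\,\cO_{W_1}(-rD_1).$$
By compactness, one $r$ works for all $x\in\ov{X'}$. Principalize $\fc_{N,r}\fc_{N+1,r}$ by Hironaka's theorem. The required divisor is $1/r$ times the difference of the divisors of $\fc_{N+1,r}$ and $\fc_{N,r}$. \hfill QED

\sk{\bf Proof of Theorem A.} We use two facts. First, the Lelong number at a point equals the generic Lelong number along the exceptional divisor of the blow-up of that point. Second, a current has no positive Lelong number if and only if its pull-back by a modification has none [Fa]. Together they show that (ii) implies (i).

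Assume (i). A divisor lying over a point of $X$ appears on a modification that is an isomorphism off that point, and such a modification extends to all of $X$. So (i) also holds for projective modifications of open subsets of $X$.

Near a point $x$ write $T=dd^c\varphi$. For a divisor $E$ over $\Spec\cO_x$, let $\phi(E)\in\nn$ be the generic Lelong number of the pull-back of $T$ along $E$. The analytic multiplier ideals satisfy
$$t\phi-A\leq\ord\cJ(t\varphi)_x\leq t\phi.$$
This is Demailly's estimate ([D2], [B-F-J]). The left inequality comes from the change of variables formula and the right one from the Ohsawa--Takegoshi theorem. So $\phi$ is an integral weight.

Theorem B gives $\pi\colon W\to U$ and $D$ with $\phi=\ord D$. The current $R=\pi^*T-[D]$ is positive by Siu's decomposition, and its Lelong numbers vanish on $\pi^{-1}(x)$. They are integers and are upper semicontinuous, so they all vanish once $U$ is shrunk.

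On any higher modification, the pull-back of $D$ is the divisorial part of the pull-back of $T$. So the divisors $D$ obtained at different points are compatible. Lemma 2.4 and Proposition 5.1 now give (ii). \hfill QED

\sk{\bf Proof of the Corollary.} Let $T$ be a positive current with minimal singularities in $\alpha$. By [Bo], $\sigma_E(\alpha)$ is the generic Lelong number of $T$ along $E$. If all $r\sigma_E(\alpha)$ are integers, apply Theorem A to $rT$. The class of $R$ is nef by [D2], and we obtain a Zariski decomposition with $N=D/r$. Conversely, if $P$ is nef, then $\sigma_E(\alpha)=\ord_EN$ for all $E$. \hfill QED

\bigskip
\begin{center}\bf Part Two: The inequality $|\db f|\leq K|f|$\end{center}

\sk{\bf 1. The similarity principle and two counter-examples}

\medskip
Let $\Omega\subset\cc^n$ be a domain and $f\colon\Omega\to\cc^m$ a continuous map. We assume that off $f^{-1}(0)$ the distribution $\db f$ is a function satisfying $|\db f|\leq K|f|$. Nothing is assumed on $f^{-1}(0)$.

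When $n=1$, one can write locally $f=Gh$, with $G$ a continuous invertible matrix and $h$ holomorphic. This is the similarity principle of Carleman, Bers and Vekua, in the form given in [G-R], Lemma 2.1. Theorem A of [G-R] gives the same conclusion when $m=1$. For $n,m>1$, Pali [P] proved that the zero set is analytic for smooth systems satisfying a finite resolution condition. Pan and Zhang [P-Z] and Shi [S] obtained unique continuation theorems.

\sk{\bf Theorem C.} {\em Let $f\not\equiv0$ be as above, and let $\Omega'\Subset\Omega$. There are a finite composition $\pi$ of blow-ups of $\Omega'$, with smooth centers lying over $f^{-1}(0)$, and an effective divisor $D$ with simple normal crossing support, such that for every local equation $s$ of $D$
$$f\circ\pi=s\,g,$$
where $g$ has no zeros and belongs to $W^{1,p}_{loc}$ for all $p<\infty$.}

\medskip
Thus, locally, a H\"older continuous invertible matrix turns $f\circ\pi$ into $(s,0,\dots,0)$. By Remmert's theorem, $f^{-1}(0)\cap\Omega'=\pi(D)$ is analytic, which answers Problem A(1) of [G-R]. Every quantity that depends only on $|f|$ up to bounded factors can now be computed on a monomial. For instance, the supremum of the $c$ for which $|f|^{-2c}$ is integrable near a zero is rational and is not attained.

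The first example shows that the blow-ups cannot be avoided.

\sk{\bf Example 1.} On $\cc\times\cc^3\times\cc^3$, with coordinates $(x,y,z)$, put
$$q_j=z_j^4,\qquad b=(z_1z_2z_3)^3,\qquad u=\frac{b\sum y_j\ov q_j}{|q|^2},\qquad f=\bigl(x-u,\ (y_iq_j-y_jq_i)_{i<j}\bigr).$$
The map $f$ is $C^1$, and
$$\db u=b|q|^{-4}\sum_{i,j}(y_iq_j-y_jq_i)\,\ov q_j\,d\ov q_i.$$
Since $|b|\,|dq|\,|q|^{-3}$ is bounded, $|\db f|\leq K|f|$. We claim that no power $|f|^N$, $N>0$, is comparable near $0$ to the norm of a holomorphic map.

Suppose otherwise. On the $x$-axis we have $|f|=|x|$. So $N$ is an integer, and some component $h$ of the holomorphic map vanishes there to order exactly $N$. As $f$ is $C^1$, $h$ vanishes to order at least $N$ at each zero of $f$. So $f^{-1}(0)$ lies in the hypersurface $\partial_x^{N-1}h=0$, which is a holomorphic graph $x=\theta(y,z)$. The points $(tb,tq,z)$ are zeros of $f$, hence $\theta(tq,z)=tb$. Differentiating at $t=0$ puts $b$ in the ideal $(z_1^4,z_2^4,z_3^4)$, which is false.

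\medskip
The second example shows that $K$ cannot be replaced by a function in $L^p$.

\sk{\bf Example 2.} Let $2<p<\infty$, let $S\subset\cc$ be any nonempty closed set, and put $d={\rm dist}(z_1,S)$. The map $f=(z_2,d^{p/2})$ has zero set $S\times\{0\}$. For $d>0$, the integral of $(|\db f|/|f|)^p$ with respect to $z_2$ is at most $Cd^{\,p(p/2-1)}d^{(2-p)p/2}=C$. So $|\db f|/|f|\in L^p_{loc}$.

\bigskip\noindent{\bf 2. Proof of Theorem C}

\sk{\bf Step 1.} {\it Restriction to discs.} Let $\gamma$ be a holomorphic map into $\Omega$. Mollifying $f$ and passing to the limit gives $|\db(f\circ\gamma)|\leq K|d\gamma|\,|f\circ\gamma|$ off the zeros of $f\circ\gamma$. When $\gamma$ is a disc, the one-variable result shows that this inequality holds across the zeros. It also shows that either $f\circ\gamma\equiv0$ or $|f\circ\gamma(t)|\asymp|t|^\nu$ near $0$, with $\nu\in\nn$.

Applying this to lines, we see that $f^{-1}(0)$ has no interior. By Fubini's theorem, $|\db f|\leq K|f|$ holds on all of $\Omega$, after $K$ is enlarged. In particular $f$ is locally H\"older continuous of exponent $1/2$.

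\sk{\bf Step 2.} {\it An $L^2$ estimate.} Fix a ball $B\Subset\Omega$ centered at $x$, and an integer $N\geq1$. Let $a\in B$. We claim that for every smooth $\db$-closed $(0,1)$-form $\omega$ with compact support in $B\setminus(f^{-1}(0)\cup\{a\})$, there is a solution of $\db v=\omega$ with
$$\int_B\frac{|v|^2}{|f|^{2N}|z-a|^{2n}}\leq C_N\int_B\frac{|\omega|^2}{|f|^{2N}|z-a|^{2n}},\leqno(8)$$
where $C_N$ does not depend on $a$ or $\omega$. The function $\log|f|$ need not be plurisubharmonic. However, its defect is a divergence, which H\"ormander's identity can absorb.

Let $F=(\tilde f,\epsilon)$, where $\tilde f$ is a mollification of $f$, so fine that $|\tilde f-f|\leq\epsilon$ and $|\db F|\leq L|F|$ on $\ov B$, with $L=2K$. Put $\beta_k=\langle\partial F/\partial\ov z_k,F\rangle/|F|^2$, so that $|\beta|\leq L$. For $\xi\in\cc^n$, let $P$ and $Q$ be the components of $\sum\xi_j\partial F/\partial z_j$ and $\sum\ov\xi_j\partial F/\partial\ov z_j$ orthogonal to $F$. Differentiation gives
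$$\sum\frac{\partial^2\log|F|^2}{\partial z_j\partial\ov z_k}\xi_j\ov\xi_k=2\operatorname{Re}\sum\frac{\partial\beta_k}{\partial z_j}\xi_j\ov\xi_k+\frac{|P|^2-|Q|^2}{|F|^2}.$$
The last term is at least $-L^2|\xi|^2$.

We take norms and adjoints with the weight $e^{-\Phi}$, where
$$\Phi=N\log|F|^2+n\log(|z-a|^2+\epsilon)+M|z|^2,\qquad M=3N^2L^2+1.$$
Let $u=\sum u_jd\ov z_j$ be smooth on $\ov B$ and in the domain of $\db^*$. Write $\ov\nabla u=(\partial u_k/\partial\ov z_j)$. The Morrey--Kohn--H\"ormander identity [H] gives
$$\|\db u\|^2+\|\db^*u\|^2\geq\|\ov\nabla u\|^2+(M-NL^2)\|u\|^2+2N\operatorname{Re}I,$$
where $I=\sum\int_B(\partial\beta_k/\partial z_j)u_j\ov u_ke^{-\Phi}$. Integrate $I$ by parts. There is no boundary term, because $u$ is in the domain of $\db^*$. We obtain
$$I=\sum_k\int_B\beta_k(\db^*u)\ov u_ke^{-\Phi}-\sum_{j,k}\int_B\beta_ku_j\ov{\frac{\partial u_k}{\partial\ov z_j}}\,e^{-\Phi}.$$
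Hence $2N|I|\leq2N^2L^2\|u\|^2+\|\db^*u\|^2+\|\ov\nabla u\|^2$, and therefore
$$\|u\|^2\leq\|\db u\|^2+2\|\db^*u\|^2.$$
Such forms are dense in the graph norm [H]. By duality there is a solution of $\db v=\omega$ with $\|v\|^2\leq2\|\omega\|^2$. A weak limit as $\epsilon\to0$ satisfies (8).

\sk{\bf Step 3.} {\it Holomorphic approximation.} We follow Demailly's method [D2]. For $N>2n$, let $\mathcal H_N$ be the Hilbert space of holomorphic functions on $B$ with $\|h\|^2=\int_B|h|^2|f|^{-2N}<\infty$. It generates a coherent ideal $\fb_N$. Let $B'$ be the concentric ball of half the radius. Write $|\fb_N|$ for the norm of a finite system of elements of $\mathcal H_N$ that generates $\fb_N$ on a ball containing $\ov{B'}$. We claim that on $B'$
$$|f|^{N+2}\lesssim|\fb_N|\lesssim|f|^{N-2n},\leqno(9)$$
with constants depending on $N$.

Let $a\in B'$ with $f(a)\neq0$. By H\"older continuity, $|f|$ stays within a factor $2$ of $|f(a)|$ on the ball of center $a$ and radius $r=c|f(a)|^2$, for a small fixed $c$. The mean value inequality on this ball gives $|h(a)|\lesssim|f(a)|^{N-2n}\|h\|$. This is the upper bound.

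Next let $\chi$ be a cutoff function supported in this ball, equal to $1$ on the ball of radius $r/2$, with $|\db\chi|\lesssim1/r$. Solve $\db v=\db\chi$ by (8). Then $v$ is holomorphic near $a$, and (8) forces $v(a)=0$. So $h=\chi-v$ is holomorphic, $h(a)=1$, and $\|h\|\lesssim|f(a)|^{-N-2}$. By Cartan's Theorem B and the open mapping theorem, $|h|\lesssim\|h\|\,|\fb_N|$ on $B'$ for all $h\in\mathcal H_N$. This gives the lower bound.

\sk{\bf Step 4.} {\it The orders of $f$ form an integral weight.} Let $E$ be a divisor over $\Spec\cO_x$, realized on a modification $\pi$ of a neighborhood of $x$. By Baire's theorem, there is a smooth point of $E$ near which each $\pi^*\fb_N$ is generated by a power of an equation of $E$. Take a disc transversal to $E$ at this point. By (9) and Step 1, $f\circ\pi$ vanishes on this disc to a finite integer order $\phi(E)$, and
$$(N-2n)\phi(E)\leq\ord_E\fb_N\leq(N+2)\phi(E).\leqno(10)$$
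So $\phi(E)$ does not depend on the choices made. By (10) and (1),
$$|\phi-N^{-1}\ord\fb_N|\leq\frac{2n}N\ord\fb_{2n+1}\leq\frac CNA.$$
Thus $\phi$ is an integral weight. Theorem B gives $\pi\colon W\to U$ and a divisor $D$ with $\phi=\ord D$.

\sk{\bf Step 5.} {\it Division.} Let $p\in\pi^{-1}(x)$, let $s$ be an equation of $D$ near $p$, and put $g=(f\circ\pi)/s$. Reading (10) on a log resolution of $\fb_N$, we find $|s|^{N+2}\lesssim|\fb_N|\circ\pi\lesssim|s|^{N-2n}$ near $p$. Combine this with (9) for large $N$. For every $\epsilon>0$ we get
$$|s|^\epsilon\lesssim|g|\lesssim|s|^{-\epsilon}$$
in some neighborhood of $p$.

For small $\epsilon$ this shows that $g\in L^{4n}$ near $p$. Off $D$ we have $|\db g|\leq K'|g|$. An analytic set is removable for the $\db$-equation with $L^2$ data ([D1], Lemma 6.9), so the inequality holds across $D$. Hence $g\in W^{1,4n}_{loc}\subset C^{1/2}$.

If $g(p)=0$, then $|g(w)|\lesssim|w-p|^{1/2}$. This contradicts the lower bound once $\epsilon\ord_ps<1/2$. So $g(p)\neq0$. After shrinking $U$, we conclude that $|f\circ\pi|\asymp|s|$ locally on $W$.

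\sk{\bf Step 6.} {\it Gluing.} The relation $|f\circ\pi|\asymp|s|$ shows that the divisors obtained at different points $x$ are compatible, and that their images lie in $f^{-1}(0)$. By Lemma 2.4, Proposition 5.1 of Part One applies. It gives a composition of blow-ups of $\Omega'$ and a divisor on it for which the same relation holds.

There $g=(f\circ\pi)/s$ is locally bounded above and away from zero. As in Step 5, $\db g$ is locally bounded across the divisor. Hence $g\in W^{1,p}_{loc}$ for all $p<\infty$, and $g$ has no zeros. Theorem C is proved.

\end{document}
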